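\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{lma}{Lemma A}
\newtheorem*{propa}{Proposition A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\ot}{\otimes}
\newcommand{\tpi}{(2\pi\sqrt{-1})}
\newcommand{\hf}{\tfrac12}
\newcommand{\fin}{{\rm fin}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
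\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}

\title[Deligne's conjecture for products of symmetric powers]
{Deligne's conjecture for $\Sym^2(g)\ot f$ and for products of symmetric powers over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67, 11F75}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be elliptic newforms of weights at least two, with arbitrary levels and characters. We prove Deligne's conjecture for every critical value of $L(s,\Sym^2(g)\ot f)$. When both weights are at least three, we prove it for every critical value of $L(s,\Sym^a(g)\ot\Sym^b(f)\ot\chi)$ with $a$ or $b$ odd. The proof rests on a rational modular symbol for $\GL(n)\times\GL(n-1)$ in which both classes may be Eisenstein.
\end{abstract}

\maketitle
\tableofcontents

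\section{Introduction}

This paper settles Deligne's conjecture \cite{Del} for the degree six $L$-function attached to the symmetric square of one elliptic newform and to a second newform. Let $f$ and $g$ be newforms of weights $\kappa'\geq2$ and $\kappa\geq2$, of any levels, with characters $\omega_f$ and $\omega_g$. The critical integers of $L(s,\Sym^2(g)\ot f)$ are
\[
\begin{cases}
2\kappa-1\leq m\leq\kappa'-1&\text{if }\kappa'\geq2\kappa\quad\text{(unbalanced case)},\\
\max(\kappa,\kappa')\leq m\leq\kappa-2+\min(\kappa,\kappa')&\text{if }\kappa'\leq2\kappa-2\quad\text{(balanced case)},
\end{cases}
\]
and there are none if $\kappa'=2\kappa-1$. For a newform $h$, let $M(h)$ be its motive \cite{Sch}, and let $c^\pm(h)$ and $\delta(h)$ be the periods of $M(h)$ defined in \cite{Del}. Put
\[
\Omega^\pm_{f,g}=
\begin{cases}
\delta(g)^3\,c^+(f)c^-(f)\,c^\pm(f)&\text{if }\kappa'\geq2\kappa,\\
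\delta(f)\delta(g)\,(c^+(g)c^-(g))^2\,c^\pm(f)&\text{if }\kappa'\leq2\kappa-2.
\end{cases}
\]
These are Deligne's periods of $\Sym^2M(g)\ot M(f)$; see the appendix. As usual, the periods of the conjugates of a motive with coefficients in $E$ are the components of one element of $(E\ot\C)^\times$.

\begin{thma}[Corollary \ref{C:A}]
For every critical integer $m$ and every $\sigma\in\Aut(\C)$, we have, with $\epsilon=(-1)^m$,
\[
\left(\frac{L(m,\Sym^2(g)\ot f)}{\tpi^{3m}\,\Omega^\epsilon_{f,g}}\right)^\sigma
=\frac{L(m,\Sym^2(g^\sigma)\ot f^\sigma)}{\tpi^{3m}\,\Omega^\epsilon_{f^\sigma,g^\sigma}}.
\]
\end{thma}

\begin{rem}
Chen and Cheng \cite{CC}, after work of Ichino \cite{Ich05} and Xue, treated the central point for trivial characters and square-free levels. Chen \cite{Ch1} then treated the central point in the unbalanced case when $\omega_g^2\omega_f=1$, under a condition on root numbers. In the balanced case, the results of Garrett--Harris \cite{GH} and Chen \cite{Ch2} on triple products give Theorem A whenever $L(m-\kappa+1,f\ot\omega_g)\neq0$, and Raghuram \cite{Rag} relates the critical values to one another. In the unbalanced case, non-central values were obtained by Furusawa--Morimoto \cite{FM} and Chen \cite{Ch3} under regularity conditions on the weights. What remained were small weights and the edge of the unbalanced range. For instance, none of these results applies when $\kappa'=2\kappa$ and $\omega_g^2\omega_f\neq1$.
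\end{rem}

Our method is not tied to the exponents $2$ and $1$.

\begin{thmb}[Corollary \ref{C:B}]
Suppose that $\kappa,\kappa'\geq3$. Let $a,b\geq0$ be integers, not both even, and let $\chi$ be a Dirichlet character. Then Deligne's conjecture holds at every critical point of the motive
\[
\Sym^aM(g)\ot\Sym^bM(f)\ot\chi
\]
over $\Q$, including the central point.
\end{thmb}

The closest earlier work is Chen's theorem on cross ratios of Rankin--Selberg $L$-values \cite{Ch3}. He deduces from it Deligne's conjecture for the symmetric powers of a single form of weight at least $5$. That theorem requires the Hodge numbers of the two factors to be far enough apart, and in particular that there be at least two critical points. In Theorem B they may be adjacent, so that the centre is the only critical point.

One would like Theorem B for all $a,b$ and all weights at least $2$, and we do not prove this. For higher symmetric powers in weight $2$, our argument would need the non-vanishing of their central values twisted by Hecke characters. When $a$ and $b$ are both even, the motive has a diagonal Hodge type, and the argument does not apply.

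Here is the idea of the proof. To study a tensor product $M\ot N$, we add motives of Hecke characters to both factors until their Hodge numbers interlace. The enlarged $L$-value is a Rankin--Selberg period of two Eisenstein series, on $\GL(n)$ and $\GL(n-1)$. Such periods diverge; they were regularized analytically by Ichino and Yamana \cite{IY}. We instead take vectors which are cuspidal for the mirabolic subgroup at one place and for its transpose at another. We show that the period then converges and is a rational modular symbol. It follows that the possible failure of Deligne's conjecture is a product of one term for each factor and an archimedean term. All three are eliminated by comparison with Hecke characters, and there is enough room in their choice to avoid central values of high degree.

Several ingredients are borrowed. The modular symbol with one Eisenstein class is due to Mahnkopf \cite{Mah} and was developed in \cite{GrH,Ch3}. Comparison with CM forms, non-tempered Eisenstein classes and induction on the symmetric power are used in \cite{Ch3}. The archimedean non-vanishing is a theorem of Jin, Liu and Sun \cite{JLS}, and the factorization of motivic periods follows Yoshida \cite{Yos}. In weight $2$ we use the twisted triple product as in \cite{CC}, and products of Eisenstein series of weight one as in \cite{BG,KM}.

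In \S2 we fix notation and recall known results. The modular symbol is constructed in \S3 and evaluated on Eisenstein classes in \S4. In \S5 we deduce an algebraicity theorem for tensor products, and in \S6 we prove Theorems A and B. The appendix contains the computations with Deligne's periods.

\section{Motives and their $L$-values}

\subsection{Notation}
Fix an imaginary quadratic field $K\subset\C$ and an element $\sigma\in\Aut(\C/K)$. The letter $F$ denotes $\Q$ or $K$. We use motives only through their Betti, de Rham and $\ell$-adic realizations. Their coefficients lie in a number field $E$ with $K\subset E\subset\C$, which we enlarge freely. We write $V^\sigma$ for $V$ with the embedding of $E$ replaced by $\sigma$. For $V$ over $K$, the $L$-function and the period $c^+(V)$ are those of $\Res_{K/\Q}V$, while Hodge types refer to the given embeddings of $K$ and $E$. Since $\sigma$ fixes $K$, the motives $V$ and $V^\sigma$ have the same Hodge types.

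Let $M(\psi)$ be the rank one motive of an algebraic Hecke character $\psi$ \cite[\S8]{Del}. A \emph{block} over $F$ is one of the following:
\begin{itemize}
\item $\Sym^rM(h)\ot M(\psi)$, where $r\geq0$, $h$ is a newform of weight at least $2$, and $\psi$ is a character of $F$;
\item for $F=\Q$, the motive $\Res_{K/\Q}M(\psi)$, where $\psi$ has type $(p,q)$ with $p\neq q$.
\end{itemize}
Blocks of rank one and blocks of the second kind are called \emph{abelian}, and so are their direct sums. A block is pure, with distinct Hodge types. By Newton--Thorne \cite{NT}, quadratic base change and the Ramanujan bound, it corresponds at all places to an isobaric automorphic representation which is everywhere essentially tempered.

Let $V$ be a direct sum of tensor products of two blocks. We call $V$ \emph{critical} if, for each of its Hodge types $(p,q)$, exactly one of $p,q$ is negative. Then $0$ is a critical point in the sense of Deligne. We call $V$ \emph{central} if it is pure of weight $-1$. For critical $V$, put $\cL(V)=L(0,V)/c^+(V)$, and let $D(V)$ be the assertion
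\[
\sigma(\cL(V))=\cL(V^\sigma).
\]
We say that $V$ is \emph{settled} if $D(V)$ holds and $L(0,V)\neq0$. Sums of settled motives are settled. If $V'$ is settled, then $D(V\oplus V')$ implies $D(V)$.

\subsection{Known results}

\begin{prop}\label{P:known}
Let $V$ be critical. Then $D(V)$ holds in each of the following cases:
\begin{enumerate}
\item $V$ is a product of two abelian blocks;
\item $V=M(h)\ot T$ with $T$ an abelian block;
\item $F=\Q$ and $V=M(h)\ot M(h')(m)$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (1), $V$ is a sum of motives of Hecke characters of $K$, and we apply \cite{Bl1}. Cases (2) and (3) are Shimura's theorems on twisted and Rankin--Selberg $L$-values \cite{Shi}, with the periods computed in \cite[\S7]{Del} and \cite{Bl2}. For a character $\psi$ of $K$, the second form is the theta series of $\psi$, possibly of weight one. Only the periods $c^\pm$ and $\delta$ of the two factors enter, and by \cite{Bl1} those of the theta series may be computed from $\Res_{K/\Q}M(\psi)$.
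\end{proof}

Let $\mathfrak X$ be the set of even Dirichlet characters of $3$-power conductor. ``Almost all'' means all but finitely many.

\begin{prop}\label{P:NV}
Let $V$ be a critical product of two blocks. Then $L(s,V)$ is entire, and the following hold.
\begin{enumerate}
\item If $V$ is not central, then $L(0,V)\neq0$.
\item Suppose that both blocks are abelian, or that $V$ is the twist of some $M(h)(m)$ by a Dirichlet character. Then $L(0,V\ot\chi)\neq0$ for almost all $\chi\in\mathfrak X$.
\item Suppose that $F=\Q$ and $V=M(h)\ot T$, with $T$ an abelian block of rank two. Then $L(0,M(h)\ot T')\neq0$ for some abelian block $T'$ with the same Hodge types as $T$.
\end{enumerate}
\end{prop}

\begin{proof}
A pole of a Rankin--Selberg factor would force a Hodge type $(p,p)$. In weight at most $-2$, part (1) is the non-vanishing on ${\rm Re}(s)\geq1$ in the unitary normalization \cite{Sha}. In weight at least $0$, it follows from the functional equation.

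In the central case of (2), $L(0,V\ot\chi)$ is a product of central values of fixed newforms twisted by $\chi$. Each is non-zero for almost all $\chi\in\mathfrak X$ by \cite{Ro1}. For (3), a cuspidal representation of $\GL_2(\A_K)$ has a finite order twist with non-zero central value \cite{Ro2}. If the base change of $h$ is not cuspidal, use (2).
\end{proof}

\begin{lm}\label{L:places}
If $V$ is critical, then $L_v(0,V)$ and $L_v(1,V^\vee)$ are both finite for infinitely many finite places $v$.
\end{lm}

\begin{proof}
We need unramified places where Frobenius has no eigenvalue $1$ on $V\oplus V^\vee(1)$. By purity, only the part $V_0$ of weight zero matters. Its Hodge types are $(p,-p)$ with $p\neq0$, so its $\ell$-adic realization is Hodge--Tate with non-zero weights. Let $\mathfrak l$ be the Lie algebra of the image of Galois. By Sen \cite{Sen}, the operator defining the Hodge--Tate grading lies in $\mathfrak l\ot\C_\ell$. Hence the determinant does not vanish identically on $\mathfrak l$. Exponentiating a small invertible element gives a Galois element without eigenvalue $1$ on $V_0$. This is an open condition, and Chebotarev's theorem applies.
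\end{proof}

\subsection{Chains}
For $x,y\in\R^2$, write $x\prec y$ if $x_1<y_1$ and $x_2>y_2$. The \emph{height} of $x$ is $x_1+x_2$. Let $H(M)\subset\Z^2$ be the set of Hodge types of $M$, and put
\[
H^*(N)=\{(-p-\hf,-q-\hf):(p,q)\in H(N)\}.
\]
Then $M\ot N$ is critical exactly when every point of $H(M)$ is comparable with every point of $H^*(N)$. For blocks, it is central exactly when these points all have the same height. The map $x\mapsto-x-(\hf,\hf)$ exchanges the roles of $M$ and $N$.

A direct sum of blocks is a \emph{chain} if its Hodge types have multiplicity one and are totally ordered by $\prec$. It need not be pure. Over $\Q$, the set of Hodge types is symmetric about the diagonal. A chain of odd rank then has one diagonal type, on which $F_\infty$ acts by a sign. The \emph{type} of a chain consists of its Hodge types and, when it is defined, this sign. Every type is realized by an abelian chain.

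A pair of chains $(\bM,\bN)$ is \emph{interlaced} if the ranks differ by one, the set $H(\bM)\cup H^*(\bN)$ is totally ordered, and its points come alternately from $\bM$ and $\bN$. The \emph{sign} $\varepsilon$ of the pair is the sign of the member of odd rank if $F=\Q$, and is $1$ if $F=K$.

\section{Modular symbols}

\subsection{Notation}
Let $n\geq2$, $G=\GL_n$ and $H=\GL_{n-1}$ over $F$, with $H$ in the upper left corner of $G$. Let $\A$ be the adeles of $F$. Put $C_n={\rm SO}(n)$ and $b_n=\lfloor n^2/4\rfloor$ if $F=\Q$. Put $C_n={\rm U}(n)$ and $b_n=n(n-1)/2$ if $F=K$. For neat levels $J$ and $J'$, set
\[
X_n=G(F)\backslash G(\A)/\R_+C_nJ,\qquad Y=H(F)\backslash H(\A)/C_{n-1}J'.
\]
For small $J'$, the oriented manifold $Y$ maps to $X_n$ and to $X_{n-1}$. It has dimension $b_n+b_{n-1}$. Cohomology groups and spaces of forms are direct limits over the levels. Integrals over $Y$ are multiplied by the volume of $J'$, for a Haar measure giving it rational volume.

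Let $\cV$ and $\cV'$ be irreducible algebraic representations of $\Res_{F/\Q}G$ and $\Res_{F/\Q}H$, with models over $K$. Fix an $H$-invariant pairing between them, defined over $K$. Then $\sigma$ acts on the Betti cohomology of the associated complex local systems. We view a differential form as a tuple of functions on $G(F)\backslash G(\A)$, its \emph{coefficients}.

\subsection{Test vectors}
Fix distinct finite places $v_1,v_2$. Let $P\subset G$ be the group of matrices with last row $(0,\dots,0,1)$, and put $R=P(F_{v_1})\times{}^tP(F_{v_2})$. Let $\tau$ be the restriction to $R$ of an irreducible supercuspidal representation of $G(F_{v_1})\times G(F_{v_2})$. For a smooth $R$-module $A$, let $A^\natural$ be the sum of its submodules isomorphic to $\tau$.

We use the following facts from \cite[\S\S3--4]{BZ}. The restriction to $P(F_v)$ of any irreducible supercuspidal representation is irreducible, and it is compactly induced from a generic character of the upper unipotent group $U(F_v)$. Thus $\tau$ does not depend on the choice made, and $\tau^\sigma\cong\tau$. Moreover $A^\natural$ is the tensor product of $\tau$ with the twisted Jacquet module of $A$. Hence \emph{the functor $A\mapsto A^\natural$ is exact}.

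For a subspace $0\neq W\subsetneq F^n$, let $N_W$ be the unipotent radical of its stabilizer, and let $\phi_W$ be the constant term of a function $\phi$ along $N_W$. Say that $W$ is \emph{relevant at} $g\in G(\A)$ if
\[
g_{v_1}^{-1}(W\ot F_{v_1})\subset\langle e_1,\dots,e_{n-1}\rangle
\quad\text{or}\quad e_n\in g_{v_2}^{-1}(W\ot F_{v_2}).
\]
This depends only on the coset $gR$. Every non-zero proper coordinate subspace is relevant at every point of $H(\A)$.

\begin{lm}\label{L:constant}
Let $\phi\in C^\infty(G(F)\backslash G(\A))^\natural$.
\begin{enumerate}
\item If $W$ is relevant at $g$, then $\phi_W(g)=0$.
\item If $\phi$ has uniform moderate growth, then its restriction to $H(F)\backslash H(\A)$ is rapidly decreasing, also in the direction of the centre.
\end{enumerate}
\end{lm}

\begin{proof}
The functional $\phi\mapsto\phi_W(g)$ is invariant under $g_v^{-1}N_W(F_v)g_v$. For $v=v_1$ or $v=v_2$, this group lies in $R$. It is the unipotent radical of a proper parabolic subgroup, so $\tau$ has no coinvariants for it. This proves (1).

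By reduction theory, each point of $H(F)\backslash H(\A)$ has a representative
\begin{equation}\label{E:siegel}
h=ak,\qquad a={\rm diag}(a_1,\dots,a_n),\quad a_i\in\R_+,\quad a_n=1,
\end{equation}
with $k$ in a fixed compact subset of $H(\A)$. Put $\|a\|=\max a_i/a_j$. Arrange the $a_i$ in decreasing order. Some ratio $\rho$ of consecutive terms is at least $\|a\|^{1/(n-1)}$. Let $W$ be spanned by the $e_i$ which come before this break. A permutation matrix moves $h$ into a fixed Siegel set of $G$ and makes $W$ standard. By \cite[I.2.10]{MW2}, there is $r$ such that
\[
|\phi(h)-\phi_W(h)|\ll_B\rho^{-B}\|a\|^r\qquad\text{for all }B.
\]
Since $\phi_W(h)=0$ by (1), we obtain (2).
\end{proof}

\subsection{Rationality}
Let $\Omega_{\rm umg}$ be the complex of $\cV$-valued forms on $X_n$ with coefficients of uniform moderate growth. It computes $H^*(X_n,\cV)$ by \cite{Bor}.

\begin{prop}\label{P:symbol}
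There is a bilinear pairing
\[
\langle\ ,\ \rangle:H^{b_n}(X_n,\cV)^\natural\times H^{b_{n-1}}(X_{n-1},\cV')\longrightarrow\C
\]
such that $\sigma\langle c,c'\rangle=\langle\sigma c,\sigma c'\rangle$, and such that
\[
\langle[\omega],[\omega']\rangle=\int_Y\omega\wedge\omega'
\]
for all closed $\omega\in\Omega_{\rm umg}^\natural$ and all closed $\omega'$ of moderate growth.
\end{prop}

\begin{proof}
Let $j:X_n\to\widehat X$ be the reductive Borel--Serre compactification. Its boundary strata are indexed by the $G(F)$-orbits of pairs $(\mathcal F,gJ)$, with $\mathcal F$ a non-trivial flag in $F^n$ and $g\in G(\A_\fin)$. Let $Z$ be the union of the strata having a representative $(\mathcal F,g)$ in which some member of $\mathcal F$ is relevant at $g$. This condition persists when the flag is refined, so $Z$ is closed.

Let $H_Z^*$ be the cohomology of $(X_n,\cV)$ with supports in the closed sets whose closure in $\widehat X$ misses $Z$. After passing to the limit over $J$, it carries commuting actions of $R$ and $\sigma$.

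Such a support has compact inverse image in $Y$. Indeed, write a divergent sequence in $Y$ as in \eqref{E:siegel}. After passing to a subsequence, $k$ converges and each $a_i/a_j$ converges in $[0,\infty]$. The image in $\widehat X$ then converges to a point of a stratum $(\mathcal F,g)$ with $g\in H(\A_\fin)$ and $\mathcal F$ a flag of coordinate subspaces. This point lies in $Z$. Therefore pull-back, cup product and integration define a $\sigma$-equivariant pairing
\begin{equation}\label{E:pair}
H_Z^{b_n}\times H^{b_{n-1}}(X_{n-1},\cV')\longrightarrow H_c^{\dim Y}(Y,\C)\longrightarrow\C.
\end{equation}

We now use the complex $\Omega_{\rm sp}$ of special forms of \cite[\S13]{GHM}. These are the forms which, near each boundary stratum, are pulled back by the geodesic retraction and are invariant under the real points of the unipotent radical. They form a complex of fine sheaves on $\widehat X$ representing $Rj_*\cV$. So $\Omega_{\rm sp}$ computes $H^*(X_n,\cV)$, and the subcomplex $\Omega_Z$ of forms vanishing near $Z$ computes $H_Z^*$. Both complexes are $R$-modules. Near any point of the compact space $\widehat X$, the coefficients of a special form are invariant under the unipotent radical and finite under the split centre of the Levi subgroup. Hence $\Omega_{\rm sp}\subset\Omega_{\rm umg}$.

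Let $\phi$ be a coefficient of a form in $\Omega_{\rm sp}^\natural$, and let $W\in\mathcal F$ be relevant at $g$. Near the stratum $(\mathcal F,g)$, the function $\phi$ is left invariant under $N_W(F_\infty)$. By strong approximation for $N_W$, it equals $\phi_W$ there, so it vanishes there by Lemma \ref{L:constant}(1). This shows that $\Omega_{\rm sp}^\natural=\Omega_Z^\natural$. By exactness, the natural map
\[
(H_Z^*)^\natural\longrightarrow H^*(X_n,\cV)^\natural
\]
is an isomorphism. It commutes with $\sigma$. We define $\langle\ ,\ \rangle$ by composing its inverse with \eqref{E:pair}.

Finally, $\Omega_{\rm sp}^\natural\to\Omega_{\rm umg}^\natural$ is a quasi-isomorphism, again by exactness. So $\omega=\omega_0+d\eta$ with $\omega_0\in\Omega_Z^\natural$ and $\eta\in\Omega_{\rm umg}^\natural$. By definition, $\langle[\omega],[\omega']\rangle=\int_Y\omega_0\wedge\omega'$. By Lemma \ref{L:constant}(2), both $\eta\wedge\omega'$ and its differential decrease rapidly on $Y$. Stokes' theorem gives $\int_Yd\eta\wedge\omega'=0$.
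\end{proof}

\section{Eisenstein classes and zeta integrals}

In this section $(\bM,\bN)$ is an interlaced pair of ranks $n$ and $n-1$ and of sign $\varepsilon$, and $V=\bM\ot\bN$. Let $\pi_1,\dots,\pi_r$ be the cuspidal constituents attached to $\bM$, normalized so that $L(s,\bM)=\prod L(s,\pi_i)$. Order them by non-increasing real exponent, and put
\[
I=\Ind(\pi_1\ot\dots\ot\pi_r)\ot|\det|^{(1-n)/2},
\]
with normalized induction. Define $I'$ from $\bN$ in the same way, with the twist $|\det|^{(n-2)/2}$. All local components are standard modules, and $L(s+\hf,I_v\times I'_v)=L_v(s,V)$. We take Whittaker functions for the standard additive character $\mathbf e$ of $\A/F$ on $G$, and for $\mathbf e^{-1}$ on $H$. The local zeta integrals are
\[
Z_v(s,W,W')=\int_{(U\cap H)(F_v)\backslash H(F_v)}W(h)W'(h)|\det h|_v^s\,dh.
\]
At finite places we use measures giving compact open subgroups rational volume.

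\subsection{The archimedean place}\label{SS:arch}
The representation $I_\infty$ is induced from characters of $\C^\times$ if $F=K$. If $F=\Q$, it is induced from nested discrete series of $\GL_2(\R)$ and at most one character. The chain condition says that $I_\infty$ is one of the irreducible generic cohomological representations considered in \cite{JLS}. It depends only on the type of $\bM$.

Let $\cV$ be the dual of the algebraic representation with the same infinitesimal character, and define $\cV'$ from $I'_\infty$ likewise. At each embedding of $F$, the infinitesimal characters of $I_\infty$ and of the dual of $I'_\infty$ have entries $\frac{1-n}2-t$. Here $t$ runs over the corresponding coordinate of the points of $H(\bM)$ and of $H^*(\bN)$ respectively. These entries interlace, so the branching law gives a non-zero $H$-invariant pairing of $\cV$ with $\cV'$.

We need the following results of \cite[\S1.1 and Theorem 1.6]{JLS}, which do not assume temperedness.
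\begin{itemize}
\item $H^i(\mathfrak g,\R_+C_n;I_\infty\ot\cV)$ vanishes for $i<b_n$. If $F=\Q$ and $n$ is even, the group of degree $b_n$ is the sum of the two characters of $\pi_0(F_\infty^\times)$. Otherwise it is a line, on which $\pi_0(F_\infty^\times)$ acts by the central character of $I_\infty\ot\cV$.
\item The functional $Z_\infty(s,\cdot,\cdot)/L_\infty(s,V)$ at $s=0$ induces a non-zero pairing between the groups of degrees $b_n$ and $b_{n-1}$ attached to $I_\infty$ and $I'_\infty$.
\end{itemize}
Since $V$ is critical, $L_\infty(0,V)$ is finite and non-zero, and we may omit it.

Suppose $F=\Q$. For the member of odd rank, the central character above takes the value $\pm\varepsilon$ at $-1$, where $\pm$ depends only on $n$. By invariance, the pairing can be non-zero on two eigenlines only if the product of their characters is the orientation character. So it is non-zero on one pair of lines, whose characters depend only on $n$ and $\varepsilon$.

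For either field $F$, we fix generators $\xi,\xi'$ of the two lines, and archimedean Whittaker functionals, once for each type and sign. The value $\wp\neq0$ of the pairing at $(\xi,\xi')$ then depends only on the types of $\bM$ and $\bN$.

\subsection{Eisenstein cohomology}
Let $H(\bM,\varepsilon)\subset H^{b_n}(X_n,\cV)$ consist of the classes on which $\pi_0(F_\infty^\times)$ acts as on $\xi$, and on which almost all spherical Hecke algebras act with the generalized eigenvalues of $I$.

\begin{lm}\label{L:Eis}
Eisenstein series define an embedding ${\rm Eis}$ of $I$ in the space of automorphic forms, on which the Whittaker coefficient is non-zero. The map $x\mapsto[x]$, where $[x]$ is the class of ${\rm Eis}(\xi\ot x)$, is an isomorphism $I_\fin\to H(\bM,\varepsilon)$.
\end{lm}

\begin{proof}
No $\pi_i$ is the twist of another by a power of $|\det|$, since two points of a chain never differ by a multiple of $(1,1)$. The inducing parameter lies in the closed positive chamber. By \cite{MW1}, the Eisenstein series are therefore holomorphic at this parameter, and every discrete representation of a Levi subgroup with this cuspidal support is cuspidal. The Whittaker coefficient is a product of Jacquet integrals divided by $\prod_{i<j}L^S(1,\pi_i\times\pi_j^\vee)$ \cite{Sha}. These $L$-values are finite, so it is non-zero.

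By \cite[Theorem 18]{Fr} and \cite{FS}, the cohomology of $X_n$ is the sum, over cuspidal supports, of the relative Lie algebra cohomology of the spaces of automorphic forms with that support. By \cite{JS}, the Hecke eigenvalues of $I$ single out one such space $\mathcal A$. Franke's filtration of $\mathcal A$ \cite[Theorem 14]{Fr} is indexed by the discrete data with this support and with parameter in the closed positive chamber. Here they are all cuspidal and conjugate to one another, with trivial stabilizers. So the filtration has one step, and derivatives of Eisenstein series give
\[
\mathcal A\cong\Ind(\pi_1\ot\dots\ot\pi_r\ot\mathcal S)\ot|\det|^{(1-n)/2}.
\]
Here $\mathfrak a$ is the Lie algebra of the split centre of the Levi subgroup modulo $\R_+$, and $\mathcal S$ is the space of polynomials on $\mathfrak a$, acted on by translation.

By \cite[III.3.3]{BW}, the cohomology of this induced module is $B^*\ot H^*(\mathfrak a,\mathcal S)$ for a graded space $B^*$. That of $I$ is, compatibly, $B^*\ot H^*(\mathfrak a,\C)$. Thus $B^*$ begins in degree $b_n$. Since $\mathcal S^{\mathfrak a}=\C$, the inclusion $I\subset\mathcal A$ induces an isomorphism in degree $b_n$.
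\end{proof}

For $x\in I_\fin$, let $W_x$ be the finite part of the Whittaker function of ${\rm Eis}(\,\cdot\ot x)$. Let $u\in\widehat\Z^\times$ satisfy $\sigma(\mathbf e(y))=\mathbf e(uy)$ on $\A_\fin$. Put $t_\sigma={\rm diag}(u^{1-n},\dots,u^{-1},1)\in H(\A_\fin)$. For a Whittaker function $W$ on $G(\A_\fin)$ or on $H(\A_\fin)$, the function $W^\sigma(g)=\sigma(W(t_\sigma g))$ is again a Whittaker function for the same character.

The Hecke eigenvalues of $I$ are rational multiples of the coefficients of the Frobenius polynomials of $\bM$. Hence $\sigma$ maps $H(\bM,\varepsilon)$ onto $H(\bM^\sigma,\varepsilon)$. By Lemma \ref{L:Eis}, the rule $\sigma[x]=[x^\sigma]$ defines an equivariant $\sigma$-linear isomorphism $x\mapsto x^\sigma$ between the finite parts of the induced representations. Whittaker functionals on these are unique up to a scalar. So there is $\alpha_0(\bM,\varepsilon)\in\C^\times$, and likewise $\beta_0(\bN,\varepsilon)\in\C^\times$, with
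\begin{equation}\label{E:alpha}
W_{x^\sigma}=\alpha_0(\bM,\varepsilon)\,W_x^\sigma,\qquad W_{x'^\sigma}=\beta_0(\bN,\varepsilon)\,W_{x'}^\sigma
\qquad(x\in I_\fin,\ x'\in I'_\fin).
\end{equation}

\subsection{The non-archimedean places}
By \cite[\S\S2, 9]{JPSS}, the quotients $Z_v(s,W,W')/L_v(s,V)$ are Laurent polynomials in $q_v^{-s}$ without common zero. For pure tensors $x,x'$, they equal $1$ at almost all places. Let $\mathcal P(W_x,W_{x'})$ be the product of their values at $s=0$. Using Lemma \ref{L:places}, choose $v_1\neq v_2$ with $L_{v_1}(0,V)$ and $L_{v_2}(1,V^\vee)$ finite.

\begin{lm}\label{L:local}
We have $\mathcal P(W_x^\sigma,W_{x'}^\sigma)=\sigma(\mathcal P(W_x,W_{x'}))$. There are pure tensors $x\in I_\fin^\natural$ and $x'\in I'_\fin$ with $\mathcal P(W_x,W_{x'})\neq0$.
\end{lm}

\begin{proof}
Each coefficient of the Laurent series $Z_v$ is a finite sum, and translation by $t_\sigma$ preserves the measure and $|\det|$. So passing to $W^\sigma,W'^\sigma$ applies $\sigma$ to the coefficients. Passing to $V^\sigma$ does the same to $L_v$. This gives the first assertion.

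For the second, only $v_1$ and $v_2$ need attention. At $v_1$, the restrictions to $P(F_{v_1})$ of the permitted $W$ are all the Whittaker functions with compact support modulo $U(F_{v_1})$. So we can make $Z_{v_1}$ a non-zero constant, and $L_{v_1}(0,V)$ is finite. At $v_2$, the same holds for $\widetilde W(g)=W(w\,{}^tg^{-1})$, where $w$ is the long Weyl element. By the local functional equation, $Z_{v_2}(s,W,W')/L_{v_2}(s,V)$ is a unit times $Z_{v_2}(-s,\widetilde W,\widetilde W')/L_{v_2}(1-s,V^\vee)$. This can be made non-zero at $s=0$.
\end{proof}

\subsection{The global formula}

\begin{thm}\label{T:factor}
There are non-zero complex numbers $\alpha(\bM,\varepsilon)$ and $\beta(\bN,\varepsilon)$, depending only on the indicated data, and a non-zero number $\gamma$, depending only on the types of $\bM$ and $\bN$, such that
\[
\sigma(\cL(\bM\ot\bN))=\alpha(\bM,\varepsilon)\,\beta(\bN,\varepsilon)\,\gamma\cdot\cL(\bM^\sigma\ot\bN^\sigma).
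\]
\end{thm}

\begin{proof}
Let $\phi\in{\rm Eis}(I^\natural)$ and $\phi'\in{\rm Eis}(I')$. By Lemma \ref{L:constant}(2), the integral
\[
\int_{H(F)\backslash H(\A)}\phi(h)\phi'(h)|\det h|^s\,dh
\]
is entire in $s$. By Lemma \ref{L:constant}(1), the constant terms of $\phi$ along standard proper parabolic subgroups vanish on $P(\A)$. This is all that the Fourier expansion of Piatetski-Shapiro and Shalika requires. So $\phi(h)=\sum_\delta W_\phi(\delta h)$, with $\delta\in(U\cap H)(F)\backslash H(F)$. For large ${\rm Re}(s)$, the gauge estimate for $W_\phi$ and the moderate growth of $\phi'$ allow us to unfold the integral to $\prod_vZ_v$. Continuing to $s=0$ and applying Proposition \ref{P:symbol}, we find for pure tensors $x\in I_\fin^\natural$ and $x'\in I'_\fin$ that
\[
\langle[x],[x']\rangle=\wp\,L(0,V)\,\mathcal P(W_x,W_{x'}).
\]
Here a constant depending only on the measures has been absorbed in $\wp$.

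The same formula holds for $x^\sigma$, $x'^\sigma$ and $V^\sigma$, with the same $\wp$. Take $x,x'$ as in Lemma \ref{L:local}. The equivariance of the pairing and \eqref{E:alpha} give
\[
\sigma(\wp)\,\sigma(L(0,V))=\wp\,\alpha_0(\bM,\varepsilon)\,\beta_0(\bN,\varepsilon)\,L(0,V^\sigma).
\]
By Lemma A in the appendix, $c^+(V)$ is a product of a factor depending on $(\bM,\varepsilon)$ and one depending on $(\bN,\varepsilon)$. The theorem follows with $\gamma=\wp/\sigma(\wp)$.
\end{proof}

\section{Algebraicity for tensor products}

\begin{lm}\label{L:five}
Let $(\bM,\bN)$, $(\bM,\bN^*)$ and $(\bM^*,\bN)$ be interlaced pairs with the same ranks and the same sign. Let $\bM^0$ and $\bN^0$ be chains of the same types as $\bM$ and $\bN$. Suppose that
\[
\bM\ot\bN^*,\quad\bM^0\ot\bN^*,\quad\bM^*\ot\bN,\quad\bM^*\ot\bN^0,\quad\bM^0\ot\bN^0
\]
are settled. Then $D(\bM\ot\bN)$ holds.
\end{lm}

\begin{proof}
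By symmetry we may assume that $\bM$ has the larger rank. For a settled pair, the factor $\alpha\beta\gamma$ of Theorem \ref{T:factor} equals $1$. The first two products give $\alpha(\bM,\varepsilon)=\alpha(\bM^0,\varepsilon)$. The next two give $\beta(\bN,\varepsilon)=\beta(\bN^0,\varepsilon)$. So the factor for $(\bM,\bN)$ equals that for $(\bM^0,\bN^0)$, which is $1$.
\end{proof}

A \emph{tight point} of a set is the midpoint of two of its points which differ by $(1,-1)$.

\begin{defn}
A block $M$ is \emph{good} if it satisfies the following conditions.
\begin{itemize}
\item[(G1)] $D(M\ot T)$ holds for every abelian block $T$ such that $M\ot T$ is critical and not central.
\item[(G2)] For every tight point $y$ of $H(M)$, there is an abelian block $T$ with $y\in H^*(T)$ such that $M\ot T\ot\chi$ is settled for almost all $\chi\in\mathfrak X$. If $F=\Q$ and $y$ is diagonal, there is such a $T$ of each sign.
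\end{itemize}
\end{defn}

The products in (G1) are settled, by Proposition \ref{P:NV}(1). Twisting by a block of rank one preserves goodness.

\begin{thm}\label{T:transfer}
Let $M$ and $N$ be good blocks over $F$ such that $M\ot N$ is critical. If $M\ot N$ is central, assume that no two consecutive points of $H(M)\cup H^*(N)$ differ by $(1,-1)$. Then $D(M\ot N)$ holds.
\end{thm}

\begin{proof}
Call the points of $\Z^2$ red and those of $(\hf,\hf)+\Z^2$ blue. A blue point is \emph{allowed} if its height differs from that of $H(M)$, or if it is a tight point of $H(M)$. Define allowed red points in the same way, using $H^*(N)$.

Let $x\prec x'$ have the same colour, and consider the points of the other colour between them. If $x'-x=(1,-1)$, the midpoint is the only one. Otherwise they have at least two different heights. When $x,x'$ are mirror images in the diagonal, the same holds for the diagonal points between them. If $F=\Q$, we make all choices below symmetrically about the diagonal.

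\emph{Step 1: filling the gaps.} The set $H(M)\cup H^*(N)$ is totally ordered. Between any two consecutive points of the same colour, insert an allowed point of the other colour. Now the colours alternate. If $F=\Q$, the two ends have the same colour by symmetry. If $F=K$ and they do not, add one more allowed point beyond one end. We obtain interlaced sets $\mathcal R\supset H(M)$ and $\mathcal B\supset H^*(N)$.

\emph{Step 2: moving the original points.} We claim that there is a set $\mathcal B^*$ of allowed blue points which has the same size as $\mathcal B$ and interlaces with $\mathcal R$. If $M\ot N$ is not central, take $\mathcal B^*=\mathcal B$.

Otherwise, all the original points have the same height $\lambda$. By our assumption, no added point has height $\lambda$. Move each $y\in H^*(N)$ to a blue point of height different from $\lambda$, keeping its position relative to $\mathcal R$. This is possible unless $y$ has the two neighbours $y\pm(\hf,-\hf)$. In that case both neighbours have height $\lambda$, so they lie in $H(M)$. Then $y$ is a tight point of $H(M)$, and we keep it. This proves the claim. In the same way we find a set $\mathcal R^*$ of allowed red points, of the same size as $\mathcal R$, interlacing with $\mathcal B$.

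\emph{Step 3: choosing the motives.} Choose abelian chains $A,\bM^*,\bM^0$ with Hodge types $\mathcal R\smallsetminus H(M)$, $\mathcal R^*$, $\mathcal R$. Choose abelian chains $B,\bN^*,\bN^0$ whose sets $H^*$ are $\mathcal B\smallsetminus H^*(N)$, $\mathcal B^*$, $\mathcal B$. Put $\bM=M\oplus A$ and $\bN=N\oplus B$. We choose the signs as required in Lemma \ref{L:five}. At tight points occurring in $A,\bM^*,B,\bN^*$, we use the blocks given by (G2).

Twist $A$ and $\bM^*$ by a character in $\mathfrak X$ so that $A\ot N$ and $\bM^*\ot N$ are settled. This is possible since $N$ is good. Then twist $B,\bN^*,\bN^0$ by another character in $\mathfrak X$. For almost all choices, $M\ot B$ and $M\ot\bN^*$ are settled, since $M$ is good. By Propositions \ref{P:known}(1) and \ref{P:NV}(2), so are
\[
A\ot B,\quad A\ot\bN^*,\quad\bM^*\ot B,\quad\bM^0\ot\bN^*,\quad\bM^*\ot\bN^0,\quad\bM^0\ot\bN^0.
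\]
Lemma \ref{L:five} now gives $D(\bM\ot\bN)$. The complement of $M\ot N$ in $\bM\ot\bN$ is settled, so $D(M\ot N)$ holds.
\end{proof}

\section{Applications}

For two distinct imaginary quadratic fields $K$, the groups $\Aut(\C/K)$ generate $\Aut(\C)$. The hypotheses of Theorems A and B are stable under conjugation. It is therefore enough to prove the assertions $D(V)$ for our arbitrary $K$ and $\sigma$.

\subsection{Symmetric powers}

\begin{prop}\label{P:good}
Let $g$ be a newform of weight $\kappa\geq2$, and put $S^r=\Sym^rM(g)$. The following hold over $\Q$ and over $K$. The blocks $S^0$ and $S^1$ are good, and $S^2$ satisfies {\rm(G1)}. If $\kappa\geq3$, every $S^r$ is good.
\end{prop}

\begin{proof}
For $r\leq1$, condition (G1) follows from Proposition \ref{P:known}. If $\kappa\geq3$, there are no tight points. If $\kappa=2$, the only tight point of $H(S^1)$ is $(\hf,\hf)$. There we take for $T$ the twist of $\Q(1)$ by a Dirichlet character of the required parity, and apply Propositions \ref{P:known}(2) and \ref{P:NV}(2).

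It remains to show that if $S^{r-1}$ and $S^r$ are good over both fields, then $S^{r+1}$ satisfies (G1) over both. Let $T$ have rank one, with $S^{r+1}\ot T$ critical and not central. We have
\[
S^r\ot(S^1\ot T)=(S^{r+1}\ot T)\oplus(S^{r-1}\ot\det S^1\ot T).
\]
The Hodge types of the second summand occur in the first, so the left side is critical. Theorem \ref{T:transfer} applies to it, and the second summand is settled. Hence $D(S^{r+1}\ot T)$ holds. For $F=\Q$ and $T=\Res_{K/\Q}M(\psi)$, the assertion is the one just proved for $S^{r+1}\ot M(\psi)$ over $K$.
\end{proof}

\begin{cor}\label{C:B}
Theorem B holds.
\end{cor}

\begin{proof}
Let $m$ be critical. Put $M=\Sym^aM(g)$ and $N=\Sym^bM(f)\ot\chi(m)$. Since $a$ or $b$ is odd, $F_\infty$ has trace zero on $M\ot N$. On a diagonal Hodge piece it would have both eigenvalues, and there would be no critical point. So $M\ot N$ is critical in our sense. Both blocks are good. Since $\kappa,\kappa'\geq3$, no two points of $H(M)\cup H^*(N)$ differ by $(1,-1)$. Apply Theorem \ref{T:transfer}.
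\end{proof}

\subsection{Weight two}
If $g$ has weight $2$, then $\Sym^2M(g)$ has tight points. The next lemma replaces (G2).

\begin{lm}\label{L:h}
Let $g$ have weight $2$. There is a newform $h$ of weight $2$ such that $\Sym^2M(g)\ot M(h)(2)$ is settled over $\Q$.
\end{lm}

\begin{proof}
Let $L$ be a real quadratic field, with discriminant $d$ and character $\eta$. Let $B$ be the quaternion algebra over $\Q$ ramified at $\infty$ and at one prime inert in $L$. Then $B_L$ is split at all finite places. So the base change of $g$ to $L$ transfers to an infinite-dimensional automorphic representation $\pi$ of $B^\times(\A_L)$, trivial at infinity.

We claim that the restriction of some $\phi\in\pi$ to $B^\times(\A_\Q)$ does not factor through the reduced norm. Otherwise, consider the closed group under which all $\phi\in\pi$ are left invariant. It contains $B^\times(L)$. For a prime $\ell$ split in $L$, it also contains the diagonal $\SL_2(\Q_\ell)$ in $\GL_2(\Q_\ell)^2$. Since $B^\times(L)$ is dense in $\GL_2(\Q_\ell)^2$, it contains all conjugates of this diagonal, and hence $\SL_2(\Q_\ell)^2$. This subgroup is normal in $B^\times(\A_L)$, so it acts trivially on $\pi$, which is absurd.

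Hence $\pi$ has a non-zero trilinear period against the transfer to $B^\times$ of a newform $h$ of weight $2$, with $\omega_g^2\omega_h=1$. By Ichino's formula \cite{Ich08}, the central value
\[
\Lambda=L(2,\Sym^2(g)\ot h)\,L(1,h\ot\omega_g\eta)
\]
of the twisted triple product $L$-function is non-zero.

Write $\sim$ for equality up to an $\Aut(\C)$-equivariant factor. We apply the algebraicity theorem for balanced twisted triple products \cite[Theorem 1.2]{Ch2}, which holds for all levels and characters. Expressing its Petersson norm through finite adjoint $L$-values \cite[Proposition 6]{Wal}, it reads
\[
\Lambda\sim\sqrt d\,\tpi^{-4}L(1,\Ad g)\,L(1,\Ad g\ot\eta)\,L(1,\Ad h).
\]
Put $Q(g)=c^+(g)c^-(g)/\delta(g)$. By Sturm's theorem \cite{Stu}, the first two adjoint values are $\sim\tpi^2Q(g)$, and the third is $\sim\tpi^2Q(h)$. By \cite{Shi}, we have $L(1,h\ot\omega_g\eta)\sim\tpi^2\sqrt d\,\delta(g)c^-(h)$. Since $\delta(g)^2\delta(h)\sim\tpi^{-3}$, we obtain
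\[
L(2,\Sym^2(g)\ot h)\sim\frac{Q(g)^2c^+(h)}{\delta(g)\delta(h)}\sim\tpi^6\,\Omega^+_{h,g}.
\]
By Proposition A, this is the required period.
\end{proof}

For the weights $(\kappa,\kappa')=(2,4)$ we also need two central values to be non-zero at once.

\begin{lm}\label{L:theta}
Let $f$ and $h$ be newforms of weights $4$ and $2$. There is a newform $\theta$ of weight $3$ such that the central values of $L(s,\theta\ot f)$ and $L(s,\theta\ot h)$ are both non-zero.
\end{lm}

\begin{proof}
Here $F=\Q$. For a Schwartz function $\Phi$ on $\A_\fin^2$ and $k=1,2$, let $E_k(\Phi)$ be the adelic Eisenstein series of weight $k$ at $s=k/2$. Classically it is $\sum'\Phi(c,d)(cz+d)^{-k}$, with Hecke's summation. Let $\pi,\pi'$ be unitary cuspidal representations of weights $l$ and $l+k$. By the Rankin--Selberg method, the Petersson product $(\phi E_k(\Phi),\phi')$ is non-zero for some $\Phi$ and some holomorphic $\phi\in\pi$, $\phi'\in\pi'$ if and only if $L(k/2,\pi\times\pi'^\vee)\neq0$.

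Since $L(1,\pi_h\times\pi_f^\vee)\neq0$, the form $(\phi E_2(\Phi),\phi')$ on $\pi_h\times\pi_f$ is non-zero. It remains non-zero on the $\Phi$ with $\int\Phi=0$. Otherwise it would give an invariant pairing between the finite parts of $\pi_h$ and $\pi_f^\vee$, contradicting strong multiplicity one. For $x\in\Q/\Z$, let $\Phi_x$ be the characteristic function of $(0,x)+\widehat\Z^2$. The $\GL_2(\A_\fin)$-translates of the $\Phi_x-\Phi_0$ span the functions of integral zero. So we can fix $\phi,\phi'$ such that the even function
\[
\lambda(x)=(\phi\,E_2(\Phi_x-\Phi_0),\phi')\qquad(x\neq0)
\]
is not identically zero.

The series $E_2(\Phi_x-\Phi_0)$ is the value $\wp_x$ of the Weierstrass function at $x$. Put $\zeta_x=E_1(\Phi_x)$. For non-zero $x,y,w$ with $x+y+w=0$, we have the classical identity
\[
(\zeta_x+\zeta_y+\zeta_w)^2=\wp_x+\wp_y+\wp_w.
\]
Suppose that $(\phi\zeta_x\zeta_y,\phi')=0$ for all $x,y$. Then $\lambda(x)+\lambda(y)+\lambda(x+y)=0$ whenever $x,y,x+y\neq0$. Replacing $y$ by $-y$ gives $\lambda(x+y)=\lambda(x-y)$ whenever $x,y,x\pm y\neq0$. As $\Q/\Z$ is divisible, $\lambda$ is constant, and hence zero. This is a contradiction.

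So $(\phi\zeta_x\zeta_y,\phi')\neq0$ for some $x,y$. The holomorphic cusp form $\phi\zeta_x$ of weight $3$ therefore has a component $\phi''$, in some cuspidal representation $\pi$, with $(\phi''\zeta_y,\phi')\neq0$. Also $(\phi\zeta_x,\phi'')\neq0$. Thus $L(\hf,\pi\times\pi_f^\vee)$ and $L(\hf,\pi_h\times\pi^\vee)$ are non-zero. Take for $\theta$ the newform of $\pi^\vee$.
\end{proof}

\begin{cor}\label{C:A}
Theorem A holds.
\end{cor}

\begin{proof}
Let $F=\Q$, $M=\Sym^2M(g)$ and $N=M(f)(m)$. By Proposition A, we must prove $D(M\ot N)$. If $\kappa,\kappa'\geq3$, this is Corollary \ref{C:B}. If $\kappa\geq3$ and $\kappa'=2$, both blocks are good and the pair is already interlaced, so Theorem \ref{T:transfer} applies.

Let $\kappa=2$, so that $H(M)=\{(0,2),(1,1),(2,0)\}$ and $\kappa'\neq3$. Take $h$ from Lemma \ref{L:h} and put $T_0=M(h)(2)$. Then $H^*(T_0)=\{(\hf,\tfrac32),(\tfrac32,\hf)\}$. Let $T$ be an abelian block with $H^*(T)=\{(-\hf,\tfrac72),(\tfrac72,-\hf)\}$. Put $\bM=M$ and
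\[
(\bN,\bN^*)=\begin{cases}(N,\ T_0)&\text{if }\kappa'=2,\\(N\oplus T_0,\ T\oplus T_0)&\text{if }\kappa'\geq4.\end{cases}
\]
Both $\bN$ and $\bN^*$ interlace with $M$. The product $M\ot\bN^*$ is settled, by Lemma \ref{L:h} and (G1). It suffices to prove $D(M\ot\bN)$, so we look for the remaining chains of Lemma \ref{L:five}. Proposition \ref{P:known} covers all the products below, and only their non-vanishing has to be arranged.

By Proposition \ref{P:NV}(2), there is a block $A$ of rank one, of Hodge type $(1,1)$ and with the sign of $M$, such that $A\ot\bN$ and $A\ot\bN^*$ are settled.

Suppose first that $\kappa'=4$, so that $m=3$. Take $\theta$ from Lemma \ref{L:theta}, and put $\bM^0=\bM^*=M(\theta)\oplus A$ and $\bN^0=\bN$. Since $M(\theta)\ot T$ is not central, all five products are settled.

Suppose now that $\kappa'\neq4$. By Proposition \ref{P:NV}(3), there is an abelian block $\Theta^0$ of Hodge types $(0,2),(2,0)$ with $\Theta^0\ot T_0$ settled. Put $\bM^0=\Theta^0\oplus A$. Then $\bM^0\ot\bN^*$ is settled.

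Next choose $x\in\Z^2$ of height different from $2$, with $x\prec(\hf,\tfrac32)$. If $\kappa'\geq5$, require also that $(m-\kappa'+\hf,m-\hf)\prec x$. This is possible, since that rectangle contains $(\kappa'-m)(m-2)\geq2$ integral points. By Proposition \ref{P:NV}(3), there is an abelian block $\Theta^*$ with $x\in H(\Theta^*)$ and $\Theta^*\ot N$ settled. Put $\bM^*=\Theta^*\oplus A$. Since $\Theta^*\ot T_0$ is not central, $\bM^*\ot\bN$ is settled.

Finally, by Proposition \ref{P:NV}(2), there is an abelian chain $\bN^0$ of the type of $\bN$ whose products with $\bM^0$ and $\bM^*$ are settled. Lemma \ref{L:five} completes the proof.
\end{proof}

\section*{Appendix: Deligne's periods}

The arguments here follow Yoshida \cite{Yos}. Recall that for $V$ critical over $\Q$, the period $c^+(V)$ is the determinant of $V_B^+\ot\C\to(V_{\rm dR}/F^0)\ot\C$ in $E$-rational bases.

\begin{lma}
For interlaced pairs $(\bM,\bN)$ of ranks $n,n-1$ and sign $\varepsilon$, we can write
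\[
c^+(\bM\ot\bN)=c_1(\bM,\varepsilon)\,c_2(\bN,\varepsilon),
\]
simultaneously for the given embedding of $E$ and for its conjugate by $\sigma$.
\end{lma}

\begin{proof}
Let $F=\Q$. Choose Betti bases of eigenvectors for $F_\infty$. Choose de Rham bases $(u_i)$ and $(u'_j)$ adapted to the Hodge filtrations, numbered by increasing Hodge number. Let $X$ and $X'$ be the period matrices. By interlacing, $F^0(\bM\ot\bN)$ is spanned by the $u_i\ot u'_j$ with $i+j>n$. Hence $c^+(\bM\ot\bN)=\Delta(X,X')$, where $\Delta$ is a non-zero polynomial over $\Z$ depending only on $n$ and $\varepsilon$.

Under changes of adapted bases for $\bM$, the polynomial $\Delta(\cdot,X')$ transforms by a character independent of $X'$. These changes form the product of a Borel subgroup and a group $\GL_{d^+}\times\GL_{d^-}$. This product has a dense orbit on $\GL_n$. So all the polynomials $\Delta(\cdot,X')$ are proportional. It follows that $\Delta(X,X')=\Delta_1(X)\Delta_2(X')$ with $\Delta_1,\Delta_2$ defined over $\Q$.

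Let $F=K$. Since $E\ot K=E\times E$, the de Rham realization of $\bM$ is a sum of two filtered $E$-spaces of dimension $n$. Also $(\Res_{K/\Q}\bM)_B^+\cong\bM_B$. So $X$ is replaced by a pair of matrices, and again the period is a polynomial depending only on $n$. The group is now the product of two Borel subgroups and $\GL_n$. It has a dense orbit on $\GL_n\times\GL_n$ by the Bruhat decomposition, and we conclude as before.
\end{proof}

For trivial characters, the next formula is in the appendix to \cite{CC}.

\begin{propa}
We have $c^\pm(\Sym^2M(g)\ot M(f))=\Omega^\pm_{f,g}$, up to the coefficient field.
\end{propa}

\begin{proof}
Put $S=\Sym^2M(g)$, so that $d^+(S)=2$ and $d^-(S)=1$. By \cite[Proposition 7.7]{Del}, we have $c^+(S)=\delta(g)c^+(g)c^-(g)$ and $c^-(S)=c^+(g)c^-(g)$. Also $\delta(S)=\delta(g)^3$.

Let $(u_i)$ and $(u'_j)$ be adapted bases for $S$ and $M(f)$. The relevant quotient of the de Rham realization has basis $u_1\ot u'_1$, $u_2\ot u'_1$, $u_3\ot u'_1$ in the unbalanced case. It has basis $u_1\ot u'_1$, $u_2\ot u'_1$, $u_1\ot u'_2$ in the balanced case. The Betti side is $S^+\ot M(f)^\pm\oplus S^-\ot M(f)^\mp$. So under changes of adapted bases, the period transforms like
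\[
\delta(S)\,c^+(f)c^-(f)\,c^\pm(f)\qquad\text{and}\qquad c^+(S)c^-(S)\,\delta(f)\,c^\pm(f)
\]
respectively. As in Lemma A, a rational polynomial in the two period matrices is determined by its character up to a rational factor.
\end{proof}

\end{document}
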